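\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\mathbf{Var}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PK}{P_{\mathrm{K}}}
\newcommand{\eps}{\varepsilon}

\title{Rapid Mixing of the Kotzig Chain on Euler Tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Kotzig chain on Euler tours has relaxation time at most $52m^2$, and mixes in $O(m^3\log\Delta)$ steps, on every connected undirected Eulerian multigraph with $m$ edges and maximum degree $\Delta$. Polynomial mixing of this chain is a question going back to Tetali and Vempala (1997), and to our knowledge it was open even for $4$-regular graphs. As a consequence, the number of Euler tours of an undirected graph has an FPRAS with running time $\widetilde O(m^4\eps^{-2})$.

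The proof builds a transport flow along a sequence of pinnings, without using canonical paths. The energy of the flow is controlled by a quadratic potential and Alexandrov's inequality for mixed discriminants.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The canonical path method of Jerrum and Sinclair~\cite{JS89} proves that a Markov chain mixes rapidly by routing a flow of low congestion through its state space. Chen, Feng, Ju, Miao, Yin and Zhang~\cite{CFJMYZ25} recently sharpened the method. They route \emph{transport flows} between conditional distributions and add up the costs along a sequence of pinnings. They applied this to matchings, and asked for its use on other basic problems in the reach of canonical paths. Transport flows have since led to faster algorithms for the permanent~\cite{CVY26,CGVY26} and to better bounds for polygon triangulations~\cite{AFST26}. Matchings themselves can now be sampled in near-linear time~\cite{MY26}.

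In those applications a polynomial bound was already available, and the goal was to lower its degree. We consider a classical chain for which the canonical path method did not produce any polynomial bound.

Let $G=(V,E)$ be a connected undirected multigraph with $m\ge1$ edges, with loops allowed. Suppose that every vertex $v$ has even degree $2d_v\le\Delta$. An \emph{Euler tour} is a closed walk that uses each edge once. We identify tours that differ only in their starting point or direction. Each visit of a tour to $v$ joins two half-edges at $v$, and we call this pair a \emph{passage}. A tour has $d_v$ passages at $v$ and $m$ passages in all. Let $\Omega$ be the set of Euler tours and let $\mu$ be the uniform distribution on $\Omega$.

The (lazy) \emph{Kotzig chain} $\PK$ stays put with probability $1/2$, and otherwise updates the tour as follows:
\begin{enumerate}
\item Choose one of the $m$ passages uniformly at random, and let $v$ be its vertex. If $d_v=1$, do nothing.
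\item Choose one of the other $d_v-1$ passages at $v$ uniformly at random.
\item (\emph{switch}) Reverse the part of the tour that lies between the two passages.
\end{enumerate}
The matrix $\PK$ is symmetric, so $\mu$ is stationary. Switches, also called $\kappa$-transformations, connect all of $\Omega$~\cite{Kot68,AK80}. We write $\gamma(\PK)$ for the spectral gap, and $T_{\mathrm{mix}}(\PK,\eps)$ for the number of steps after which the chain is within total variation distance $\eps$ of $\mu$ from every start.

For \emph{directed} graphs, the BEST theorem counts Euler tours by a determinant~\cite{AEB51}. The undirected problem is very different. Brightwell and Winkler~\cite{BW05} proved that exact counting is $\#\mathrm{P}$-complete and left approximate counting open. Ge and \v{S}tefankovi\v{c}~\cite{GS12} extended the hardness to $4$-regular planar graphs. Tetali and Vempala~\cite{TV01} proposed sampling by switches and gave a canonical path analysis for maximum degree at most six, but that analysis was later found to contain an error (see~\cite{Cre10}). Positive results have been obtained for special families, such as series-parallel graphs~\cite{CCM12} and complete or dense well-connected graphs~\cite{MR98,Isa11}.

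We show that the chain mixes rapidly on all graphs.

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected Eulerian multigraph with $m$ edges, maximum degree $\Delta$, and at least two Euler tours. Then
\[
\gamma(\PK)\ge\frac1{52m^2}
\qquad\text{and}\qquad
T_{\mathrm{mix}}(\PK,\eps)=O\bigl(m^3\log\Delta+m^2\log(1/\eps)\bigr).
\]
\end{theorem}

The algorithmic consequence is the following, proved in Section~\ref{sec:counting}. The notation $\widetilde O$ hides factors polylogarithmic in $m$ and $1/\eps$.

\begin{theorem}\label{thm:fpras}
Given a connected undirected Eulerian multigraph with $m$ edges and $\eps\in(0,1)$, one can sample an Euler tour within total variation distance $\eps$ of uniform in time $\widetilde O(m^3)$. One can also estimate the number of Euler tours within a factor $1\pm\eps$, with probability at least $3/4$, in time $\widetilde O(m^4\eps^{-2})$.
\end{theorem}

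The proof has two main ingredients, outlined in Section~\ref{sec:outline}:
\begin{itemize}
\item First, we construct a \emph{self-correcting flow}. We reveal the tour one passage at a time. In each round we send flow along switches so as to cancel the error that has just become visible, including the error caused by earlier rounds. As in~\cite{CFJMYZ25}, the costs of the rounds add up.
\item Second, we show that these errors do not build up. The divergence of the flow is a quadratic form in the directions in which the tour traverses the edges. A mixed discriminant of this form bounds the next error, and on average that mixed discriminant can only move in the favorable direction. This replaces the injective encoding by which congestion is usually bounded.
\end{itemize}
Section~\ref{sec:related} discusses the origins of these ideas and the relation to counting common bases of matroids.

\section{Technical Results and Proof Outline}\label{sec:outline}

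For a reversible chain $P$ with stationary distribution $\mu$, the Dirichlet form is $\mathcal E_P(f,f)=\frac12\E[(f(X)-f(X'))^2]$, where $X\sim\mu$ and $X'\sim P(X,\cdot)$. The spectral gap $\gamma(P)$ is the largest $\gamma$ such that $\gamma\Var_\mu[f]\le\mathcal E_P(f,f)$ for all $f$. For a random variable $Y$ we write $\|Y\|=\E[Y^2]^{1/2}$.

\subsection{Rapid mixing via self-correcting flows}

In this subsection $\mu$ is any distribution on a finite set $\Omega$, and $X\sim\mu$.

\begin{definition}[revealing scheme]
A \emph{revealing scheme} consists of $N$ rounds. Let $\F_i$ denote the queries and answers of the first $i$ rounds. In round $i$, a \emph{query} $q_i$, which is a function on $\Omega$, is drawn from a finite set with probabilities that depend only on $\F_{i-1}$. The \emph{answer} $\xi_i=q_i(X)$ is then revealed. We require that $\F_N$ determine $X$.

Let $\G_i$ denote $\F_{i-1}$ together with $q_i$. For each value of $\G_i$, the scheme specifies a chain $P_i$ on the states consistent with $\F_{i-1}$, reversible with respect to the conditional law of $X$. Let $X_i'\sim P_i(X,\cdot)$ and $\xi_i'=q_i(X_i')$. These two variables are not revealed.
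\end{definition}

\begin{definition}[local gap]
The scheme has \emph{local gap} $\gamma>0$ if, for every round $i$, every value of $\G_i$ and every function $\phi$ of the answer,
\[
\gamma\cdot\Var[\phi(\xi_i)\mid\G_i]\le\tfrac12\E\bigl[(\phi(\xi_i)-\phi(\xi_i'))^2\mid\G_i\bigr].
\]
\end{definition}

The local gap concerns a single answer, so it is much weaker than the local Poincar\'e inequalities of~\cite{CFJMYZ25}. It allows the following construction.

\begin{construction}[self-correcting flow]\label{con:flow}
Suppose the scheme has a positive local gap, and let $g:\Omega\to\R$ have mean zero. We define real functions $A_0=0,A_1,\dots,A_N$, where $A_i$ is determined by $\F_i$ and is defined on the states consistent with $\F_i$. They satisfy
\begin{equation}\label{eq:invariant}
\E[A_i(X)\mid\F_i]=\E[g(X)\mid\F_i].
\end{equation}
In round $i$, fix $\G_i$ and proceed as follows:
\begin{enumerate}
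\item Let $r_i=\E[g(X)-A_{i-1}(X)\mid\F_i]$. This \emph{error} is a function of $\xi_i$. It has mean zero given $\G_i$, by \eqref{eq:invariant} for $i-1$.
\item Choose a function $\phi_i$ of the answer that solves
\begin{equation}\label{eq:poisson}
\E[\phi_i(\xi_i)-\phi_i(\xi_i')\mid\F_i]=r_i .
\end{equation}
This is the Poisson equation of the reversible chain $\xi_i\mapsto\xi_i'$. It is solvable because that chain has a positive gap.
\item Set $A_i=A_{i-1}+B_i$, where $B_i(x)=\sum_{x'}P_i(x,x')\bigl(\phi_i(q_i(x))-\phi_i(q_i(x'))\bigr)$. Then \eqref{eq:poisson} gives \eqref{eq:invariant} for $i$.
\end{enumerate}
\end{construction}

The function $B_i$ is the divergence of a flow along the transitions of $P_i$. That flow corrects the conditional means given $\xi_i$, but it creates new errors for later rounds. We need these errors to stay bounded.

\begin{definition}[stability]
The scheme is \emph{$C$-stable} if, for every $g$ of mean zero and every round $i$,
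\[
\bigl\|\E[A_{i-1}(X)\mid\F_i]-\E[A_{i-1}(X)\mid\F_{i-1}]\bigr\|^2\le C\,\bigl\|\E[A_{i-1}(X)\mid\F_{i-1}]\bigr\|^2 .
\]
\end{definition}

\begin{theorem}\label{thm:general}
If a revealing scheme has local gap $\gamma$ and is $C$-stable, then for every $f:\Omega\to\R$,
\[
\Var_\mu[f]\le\frac{1+C}{2\gamma}\Bigl(\sum_{i=1}^N\|f(X)-f(X_i')\|\Bigr)^2 .
\]
\end{theorem}

Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}.

\subsection{Application to the Kotzig chain}\label{sec:setup}

\paragraph{Tours and signs.}
Let $H$ be the set of $2m$ half-edges and let $H_v$ be the set of half-edges at $v$. We regard $E$ as a perfect matching of $H$. We identify a tour with its set $T$ of passages. Thus a tour is a perfect matching $T$ of $H$, with each pair inside some $H_v$, such that $E\cup T$ is a single cycle. We write $T(h)$ for the partner of $h$.

Let $s_T\in\{\pm1\}^H$ be the \emph{sign vector} that alternates along this cycle. It is defined up to a global sign, and it tells incoming half-edges from outgoing ones. If $h\ne x$ are at the same vertex and have equal signs, then switching their passages gives the tour
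\[
T^{hx}=T\setminus\bigl\{\{h,T(h)\},\{x,T(x)\}\bigr\}\cup\bigl\{\{h,x\},\{T(h),T(x)\}\bigr\}.
\]
In $T^{hx}$ the half-edges $h$ and $T(h)$ have equal signs, and switching their passages gives back $T$.

A \emph{pinning} $\sigma$ is a set of disjoint pairs, each inside some $H_v$. Half-edges that $\sigma$ does not cover are \emph{free}. We write $\sigma+hk$ for $\sigma\cup\{\{h,k\}\}$. Let $\Omega_\sigma$ be the set of tours that contain $\sigma$, and let $Z_\sigma=|\Omega_\sigma|$. The pinning is \emph{feasible} if $Z_\sigma>0$. In that case the subscript $\sigma$ on $\Pr$, $\E$ or $\Var$ refers to a uniform $T\in\Omega_\sigma$.

\begin{construction}[revealing scheme for Euler tours]\label{con:scheme}
Go through the vertices in a fixed order and spend $d_v-1$ consecutive rounds at $v$. Consider a round at $v$. Let $\sigma$ be the set of passages revealed so far, and let $R$ be the set of free half-edges at $v$, with $|R|=2d\ge4$.
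\begin{enumerate}
\item Choose $h\in R$ uniformly at random and reveal $T(h)$.
\item The chain $P_i$ moves from $T$ to $T^{hx}$, where $x$ is uniform among the $d-1$ elements of $R\setminus\{h\}$ that have the sign of $h$.
\end{enumerate}
\end{construction}

Given the history, $T$ is uniform on $\Omega_\sigma$. The map $(T,x)\mapsto(T^{hx},T(h))$ is an involution, so $P_i$ is reversible. The answer for $T^{hx}$ is $x$. After the last round each vertex has two free half-edges, so $T$ is determined.

\begin{lemma}\label{lem:gap}
The scheme in Construction~\ref{con:scheme} has local gap $1/2$.
\end{lemma}

\paragraph{The flow as a quadratic form.}
For a quadratic form $a$ on $\R^H$, let $a(z,z')$ be the associated symmetric bilinear form, and let $a(T)=a(s_T)$. For $p\in\R^H$ we write $p^2$ for the form $z\mapsto\langle p,z\rangle^2$. Let $\one_S$ be the indicator vector of $S\subseteq H$, and define
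\[
y_{hx}=\tfrac14\,\one_{\{h,x\}}^2,\qquad\text{so that}\qquad y_{hx}(T)=\one[s_T(h)=s_T(x)].
\]
Suppose that round $i$ reveals $T(h)=k$. Extend $\phi_i$ by zero to answers of probability zero. Then $B_i(T)=b_i(T)$ for the quadratic form
\begin{equation}\label{eq:increment}
b_i=\frac1{d-1}\sum_{x\in R\setminus\{h,k\}}\bigl(\phi_i(k)-\phi_i(x)\bigr)\,y_{hx}.
\end{equation}
Hence $A_i(T)=a_i(T)$, where $a_0=0$ and $a_i=a_{i-1}+b_i$.

\paragraph{The potential.}
An \emph{opening at $v$} is a partition $\Pi$ of $H$ into one block of size four inside $H_v$ and $m-2$ pairs, each inside some $H_u$. It \emph{extends} $\sigma$ if every pair of $\sigma$ is a block. Let $G_\Pi$ be the graph that has the blocks as vertices and $E$ as edges. We call $\Pi$ \emph{connected} if $G_\Pi$ is connected.

A connected $G_\Pi$ consists of two closed trails through its vertex of degree four. We call them the \emph{lobes} of $\Pi$. For $j=1,2$, let $\ell_j\in\{0,\pm1\}^H$ alternate in sign along the half-edges of lobe $j$ and vanish elsewhere. The two ends of a lobe receive opposite signs. Of the three ways to pair up the block of size four, exactly two give tours. Their sign vectors are $\ell_1+\ell_2$ and $\ell_1-\ell_2$, and they differ by a switch.

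\begin{definition}[potential]\label{def:potential}
For quadratic forms $a,b$ and a connected opening $\Pi$, let
\[
D_\Pi(a,b)=a(\ell_1)b(\ell_2)+a(\ell_2)b(\ell_1)-2a(\ell_1,\ell_2)\,b(\ell_1,\ell_2).
\]
Let $D_\Pi=0$ if $\Pi$ is not connected. For a pinning $\sigma$ with $2d\ge4$ free half-edges at $v$, define
\[
Q^v_\sigma(a,b)=\sum_{\substack{\Pi\text{ opening at }v\\ \Pi\text{ extends }\sigma}}D_\Pi(a,b),
\qquad
K^v_\sigma(a,b)=\frac{4\,Q^v_\sigma(a,b)}{\binom d2 Z_\sigma}.
\]
The second quantity is defined only for feasible $\sigma$. If $\sigma$ is infeasible, then $Q^v_\sigma=0$.
\end{definition}

The next two lemmas are the core of the proof. The first says that the potential bounds the influence of one passage on any quadratic observable. The second says that the flow keeps the potential nonnegative on average.

\begin{lemma}[influence bound]\label{lem:influence}
Let $\sigma$ be feasible, and let $R$ be its set of free half-edges at $v$, with $|R|=2d\ge4$. For every quadratic form $a$,
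\[
\frac1{2d}\sum_{h\in R}\Var_\sigma\bigl[\E_\sigma[a(T)\mid T(h)]\bigr]\le12\,\E_\sigma[a(T)]^2-9\,K^v_\sigma(a,a).
\]
\end{lemma}

\begin{lemma}[monotonicity of the potential]\label{lem:monotone}
Let $\sigma_i$ be the pinning after $i$ rounds. If round $i$ takes place at $v$, then
$\E\bigl[K^v_{\sigma_{i-1}}(a_{i-1},a_{i-1})\bigr]\ge0$.
\end{lemma}

Lemmas~\ref{lem:gap}, \ref{lem:influence} and~\ref{lem:monotone} are proved in Section~\ref{sec:application}. They imply the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:influence} with $\sigma=\sigma_{i-1}$ and $a=a_{i-1}$, take expectations, and use Lemma~\ref{lem:monotone}. This shows that the scheme is $12$-stable. By Lemma~\ref{lem:gap}, Theorem~\ref{thm:general} applies with $(1+C)/(2\gamma)=13$.

For $d_v\ge2$, let $\delta_v=\E[(f(T)-f(T'))^2]$, where $T\sim\mu$ and $T'$ is obtained by switching a uniformly random pair of passages at $v$. Put $\delta_v=0$ if $d_v=1$. Then $\mathcal E_{\PK}(f,f)=\frac1{4m}\sum_vd_v\delta_v$.

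Given $T$, the scheme reveals the passages at $v$ in uniformly random order. In each round at $v$, the chain $P_i$ switches the newly revealed passage with a uniformly random unrevealed one. The switched pair is therefore uniform among all pairs of passages at $v$, and $\|f(X)-f(X_i')\|^2=\delta_v$. Since $\sum_vd_v=m$, the Cauchy--Schwarz inequality gives
\[
\Var_\mu[f]\le13\Bigl(\sum_v(d_v-1)\sqrt{\delta_v}\Bigr)^2\le13m\sum_vd_v\delta_v=52m^2\,\mathcal E_{\PK}(f,f).
\]
The chain is lazy, so $T_{\mathrm{mix}}(\PK,\eps)\le\lceil\gamma(\PK)^{-1}\log(|\Omega|/\eps)\rceil$; see~\cite[Chapter~12]{LP17}. Finally, $|\Omega|\le\prod_v(2d_v-1)!!\le\Delta^m$.
\end{proof}

\section{General Approach to Mixing Times}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Run Construction~\ref{con:flow} with $g=f-\E_\mu[f]$, and put $g_i=\E[g(X)\mid\F_i]$.

We first bound the errors. By \eqref{eq:invariant} for $i-1$,
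\[
r_i=(g_i-g_{i-1})-\bigl(\E[A_{i-1}(X)\mid\F_i]-\E[A_{i-1}(X)\mid\F_{i-1}]\bigr).
\]
By stability and \eqref{eq:invariant}, the second term has norm at most $\sqrt C\,\|g_{i-1}\|$. Also $\|g_i-g_{i-1}\|^2+\|g_{i-1}\|^2=\|g_i\|^2\le\|g(X)\|^2$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:error}
\|r_i\|\le\|g_i-g_{i-1}\|+\sqrt C\,\|g_{i-1}\|\le\sqrt{1+C}\,\|g(X)\| .
\end{equation}

Next we bound the energy $e_i=\frac12\|\phi_i(\xi_i)-\phi_i(\xi_i')\|^2$ of round $i$. Given $\G_i$, the pair $(X,X_i')$ is exchangeable. Hence $e_i=\E[\phi_i(\xi_i)\,r_i]$ by \eqref{eq:poisson}. Since $r_i$ has mean zero given $\G_i$, the local gap yields
\[
e_i\le\E\bigl[\Var[\phi_i(\xi_i)\mid\G_i]\bigr]^{1/2}\|r_i\|\le\sqrt{e_i/\gamma}\;\|r_i\| .
\]
Together with \eqref{eq:error}, this gives $e_i\le(1+C)\|g(X)\|^2/\gamma$.

Since $\F_N$ determines $X$, equation \eqref{eq:invariant} gives $g(X)=A_N(X)=\sum_iB_i(X)$. Using exchangeability once more,
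\begin{align*}
\|g(X)\|^2=\sum_{i}\E[g(X)B_i(X)]
&=\frac12\sum_i\E\bigl[(f(X)-f(X_i'))(\phi_i(\xi_i)-\phi_i(\xi_i'))\bigr]\\
&\le\sum_i\sqrt{\frac{e_i}2}\;\|f(X)-f(X_i')\|\\
&\le\sqrt{\frac{1+C}{2\gamma}}\;\|g(X)\|\sum_i\|f(X)-f(X_i')\| .
\end{align*}
The theorem follows because $\|g(X)\|^2=\Var_\mu[f]$.
\end{proof}

\section{Application to the Kotzig Chain}\label{sec:application}

This section proves the three lemmas of Section~\ref{sec:setup}:
\begin{itemize}
\item In Section~\ref{sec:partner}, we determine the law of one passage and prove Lemma~\ref{lem:gap}.
\item In Section~\ref{sec:hyperbolic}, we express the potential through determinants and mixed discriminants.
\item In Sections~\ref{sec:influence} and~\ref{sec:monotone}, we use these expressions to prove Lemmas~\ref{lem:influence} and~\ref{lem:monotone}.
\end{itemize}

\subsection{The law of one passage}\label{sec:partner}

Let $\sigma$ be feasible, let $R$ be its set of free half-edges at $v$, with $|R|=2d\ge4$, and let $h\in R$. For $T\in\Omega_\sigma$, delete from the cycle $E\cup T$ the $d$ passages that lie inside $R$. This leaves $d$ paths, whose ends form a perfect matching $O$ of $R$. Write $o=O(h)$.

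Condition on all passages outside $R$, which determines $O$. The restriction $\pi$ of $T$ to $R$ is then uniform among the perfect matchings for which $O\cup\pi$ is a single cycle. The signs on $R$ alternate along this cycle. The law of $\pi$ is invariant under all permutations of $R$ that preserve $O$. Since $T(h)\ne o$, it follows that $T(h)$ is uniform on $R\setminus\{h,o\}$. Therefore, for $k\in R\setminus\{h\}$,
\begin{equation}\label{eq:theta}
\theta_{hk}:=(2d-2)\,\Pr_\sigma[T(h)=k]=\Pr_\sigma[o\ne k]\le1 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $(\xi,\xi')$ be the pair of answers for the query $h$. Keep the conditioning above, and take distinct $k,x\in R\setminus\{h,o\}$.

Given also $T(h)=k$, the half-edge $x$ has the sign of $h$ with probability at least $1/2$. Indeed, this is certain if $x=O(k)$. Otherwise exactly one of $x$ and $O(x)$ has the sign of $h$, and transposing them preserves the conditional law. So $(\xi,\xi')=(k,x)$ with conditional probability at least
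\[
\frac1{2d-2}\cdot\frac12\cdot\frac1{d-1}=\frac1{(2d-2)^2}.
\]
This is the probability of $(k,x)$ for two independent uniform elements of $R\setminus\{h,o\}$. Hence, for every $\phi$,
\[
\tfrac12\E\bigl[(\phi(\xi)-\phi(\xi'))^2\bigr]\ge\E\bigl[\Var[\phi(\xi)\mid o]\bigr]=\Var[\phi(\xi)]-\Var\bigl[\E[\phi(\xi)\mid o]\bigr].
\]

It remains to show that the last term is at most $\frac12\Var[\phi(\xi)]$. This is clear if $o$ is deterministic. Otherwise $\xi$ has full support on $R\setminus\{h\}$, and
\[
\E[\phi(\xi)\mid o]=\frac1{2d-2}\Bigl(\sum_{k\in R\setminus\{h\}}\phi(k)-\phi(o)\Bigr).
\]
So the self-adjoint Markov operator $\phi\mapsto\E[\E[\phi(\xi)\mid o]\mid\xi]$ shrinks $\max\phi-\min\phi$ by a factor of at least $2d-2\ge2$. Its eigenvalues on functions of mean zero are therefore at most $1/2$, which is the required bound.
\end{proof}

\subsection{The potential as a mixed discriminant}\label{sec:hyperbolic}

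Fix an edge $e_0$. For an opening $\Pi$ and $p,p'\in\R^H$, let $\omega_\Pi(p,p')$ be the determinant of the $2m\times2m$ matrix with rows
\[
p,\qquad p',\qquad \one_B\ \ (B\in\Pi),\qquad \one_e\ \ (e\in E\setminus\{e_0\}).
\]
The order of the rows will not matter, as only the square of $\omega_\Pi$ is used.

\begin{lemma}\label{lem:det}
For every opening $\Pi$ we have $D_\Pi(p^2,p'^2)=\omega_\Pi(p,p')^2$.
\end{lemma}

\begin{proof}
Let $\widehat G$ be the bipartite multigraph whose nodes are the blocks of $\Pi$ and the edges of $G$. Each half-edge gives one link, which joins its block to its edge. The last $2m-2$ rows form the node--link incidence matrix of $\widehat G$, with the row of $e_0$ deleted.

If $\Pi$ is not connected, some component of $\widehat G$ avoids $e_0$. The block rows and the edge rows of that component have the same sum. Both sides of the identity then vanish.

If $\Pi$ is connected, take $p$ and $p'$ to be the unit vectors of two half-edges, one from each lobe. Deleting these two links from $\widehat G$ leaves a spanning tree. Expanding the determinant along the leaves of this tree gives $\omega_\Pi(p,p')=\pm1$. In particular, the last $2m-2$ rows are independent. They are orthogonal to $\ell_1$ and $\ell_2$, so they span the orthogonal complement of these two vectors. The alternating form $\omega_\Pi$ vanishes whenever one of its arguments lies in that span. Hence, for all $p,p'$,
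\[
\omega_\Pi(p,p')=\pm\bigl(\langle p,\ell_1\rangle\langle p',\ell_2\rangle-\langle p,\ell_2\rangle\langle p',\ell_1\rangle\bigr),
\]
where the constant is fixed by the special case. The square of this expression is $D_\Pi(p^2,p'^2)$.
\end{proof}

The \emph{mixed discriminant} $\mathsf D$ is the symmetric multilinear function of $M$ quadratic forms on $\R^M$ that satisfies $\mathsf D(p_1^2,\dots,p_M^2)=\det(p_1,\dots,p_M)^2/M!$. We use the following classical inequality.

\begin{theorem}[Alexandrov~\cite{Ale38}; see also~\cite{SvH19}]\label{thm:alexandrov}
Let $b,c_3,\dots,c_M$ be positive semidefinite quadratic forms on $\R^M$, and let $a$ be any quadratic form. Then
\[
\mathsf D(a,b,c_3,\dots,c_M)^2\ge\mathsf D(a,a,c_3,\dots,c_M)\,\mathsf D(b,b,c_3,\dots,c_M).
\]
\end{theorem}

\begin{lemma}[hyperbolicity]\label{lem:hyperbolic}
Suppose $\sigma$ has exactly four free half-edges at $v$. Then $Q^v_\sigma(a,b)^2\ge Q^v_\sigma(a,a)\,Q^v_\sigma(b,b)$ for every quadratic form $a$ and every positive semidefinite $b$.
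\end{lemma}

\begin{proof}
An opening at $v$ that extends $\sigma$ is specified by choosing, for each $u\ne v$, a perfect matching of the free half-edges at $u$. We first rewrite the sum over one such choice.

Let $R$ be a set of size $2d\ge2$. For a perfect matching $\pi$ of $R$, let $w_\pi=\bigwedge_{B\in\pi}\one_B$. For $S\subseteq R$ with $|S|=d-1$, let $w_S=\one_R\wedge\bigwedge_{x\in S}\one_{\{x\}}$. These are elements of $\bigwedge^d\R^R$, defined up to sign. We claim that, for some $c>0$,
\begin{equation}\label{eq:schur}
\sum_\pi w_\pi w_\pi^{\top}=c\sum_Sw_Sw_S^{\top}.
\end{equation}
Since $\one_R=\sum_{B\in\pi}\one_B$, all of these vectors lie in $U=\one_R\wedge\bigwedge^{d-1}\R^R$. As a representation of the symmetric group of $R$, the space $U$ is the $(d-1)$-st exterior power of the standard representation. It is therefore irreducible~\cite[Proposition~3.12]{FH91}. Both sides of \eqref{eq:schur} are nonzero positive semidefinite operators on $U$ that commute with the group. Each is thus a positive multiple of the identity on $U$, which proves the claim.

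By Lemma~\ref{lem:det}, $Q^v_\sigma(p^2,p'^2)$ is a sum of squared determinants. Let $u\ne v$ have a free set $R$ of size $2d\ge2$. When all other rows are fixed, the determinant is a linear function of $w_\pi$, where $\pi$ is the matching chosen at $u$. By \eqref{eq:schur}, we may replace the sum over $\pi$ by $c$ times a sum over $S$, with rows $\one_R$ and $\one_{\{x\}}$ for $x\in S$. Do this at every such $u$ in turn. Multilinearity then gives
\[
Q^v_\sigma(p^2,p'^2)=c'\,\mathsf D(p^2,p'^2,c_3,\dots,c_{2m})
\]
for a constant $c'>0$. The list $c_3,\dots,c_{2m}$ consists of the following forms:
\begin{itemize}
\item $\one_B^2$, where $B$ is an edge other than $e_0$, a pair of $\sigma$, or the nonempty free set of a vertex;
\item $d-1$ copies of $z\mapsto\sum_{x\in R}z_x^2$, for each $u\ne v$ with a free set $R$ of size $2d\ge2$.
\end{itemize}
All of these are positive semidefinite. The forms $p^2$ span the space of quadratic forms, so $Q^v_\sigma(a,b)=c'\,\mathsf D(a,b,c_3,\dots,c_{2m})$ for all $a,b$. Now apply Theorem~\ref{thm:alexandrov}.
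\end{proof}

\subsection{Bounding the influence of one passage}\label{sec:influence}

We first prove a sharper bound for four free half-edges. We then reduce the general case to it.

\begin{lemma}\label{lem:four}
Suppose $\sigma$ is feasible and has exactly four free half-edges at $v$, one of which is $h$. For every quadratic form $a$,
\[
\Var_\sigma\bigl[\E_\sigma[a(T)\mid T(h)]\bigr]\le\E_\sigma[a(T)]^2-K^v_\sigma(a,a).
\]
\end{lemma}

\begin{proof}
Write $K=K^v_\sigma$, and let $k$ range over the other three free half-edges at $v$. For a connected opening $\Pi$, Definition~\ref{def:potential} gives
\[
D_\Pi(p^2,a)=a\bigl(\langle p,\ell_1\rangle\ell_2-\langle p,\ell_2\rangle\ell_1\bigr).
\]
Take $p=\one_{\{h,k\}}$, with $\Pi$ an opening at $v$ that extends $\sigma$. If $h$ and $k$ are the ends of one lobe, the argument of $a$ is zero. Otherwise it is the sign vector of the tour obtained from $\Pi$ by pairing $h$ with $k$. Every tour in $\Omega_{\sigma+hk}$ arises in this way from exactly one $\Pi$. Therefore, for every quadratic form $a$,
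\begin{equation}\label{eq:pairing}
K(y_{hk},a)=\E_\sigma\bigl[a(T)\,\one[T(h)=k]\bigr].
\end{equation}

Put $\bar a=\E_\sigma[a(T)]$ and $\psi(k)=\E_\sigma[a(T)\mid T(h)=k]-\bar a$, with $\psi(k)=0$ if the event is impossible. The variance to be bounded is $V=\E_\sigma[\psi(T(h))^2]$. Define
\[
b=\sum_ky_{hk},\qquad c=\sum_k\psi(k)\,y_{hk}.
\]
Let $T'$ be obtained from $T$ by switching its two free passages at $v$. It is also uniform on $\Omega_\sigma$. Exactly one $k$ has the sign of $h$ in $T$, namely $k=T'(h)$. So $b(T)=1$ and $c(T)=\psi(T'(h))$. Now \eqref{eq:pairing} gives
\begin{gather*}
K(b,b)=1,\qquad K(b,a)=\bar a,\qquad K(c,b)=0,\qquad K(c,a)=V,\\
K(c,c)=\E_\sigma\bigl[\psi(T(h))\,\psi(T'(h))\bigr]\ge-V .
\end{gather*}
The form $a^*=a-\bar ab+c$ satisfies $K(a^*,b)=0$, and $b$ is positive semidefinite. Lemma~\ref{lem:hyperbolic} therefore implies
\[
0\ge K(a^*,a^*)=K(a,a)-\bar a^2+2V+K(c,c)\ge K(a,a)-\bar a^2+V.\qedhere
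\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:influence}]
Write $Z=Z_\sigma$ and $\bar a=\E_\sigma[a(T)]$. For distinct $h,k\in R$, let $\theta_{hk}$ be as in \eqref{eq:theta}. Let $\eta_{hk}=\E_{\sigma+hk}[a(T)]-\bar a$, with $\eta_{hk}=0$ if $\theta_{hk}=0$. Both quantities are symmetric in $h$ and $k$.

\paragraph{An auxiliary graph.}
Fix $h$ and $k$, and abbreviate $\theta=\theta_{hk}$ and $\eta=\eta_{hk}$. Form a graph $G'$ by moving $h$ and $k$ to a new vertex $u$, and adding two edges $\{\alpha,\bar\alpha\}$ and $\{\beta,\bar\beta\}$, with $\alpha,\beta$ at $u$ and $\bar\alpha,\bar\beta$ at $v$. Then $u$ has degree four and $\sigma$ is a pinning of $G'$. We regard $a$ as a form that ignores the four new coordinates.

The tours of $G'$ that contain $\sigma$ fall into three classes, according to their passages at $u$:
\begin{itemize}
\item If the passages are $\{h,\alpha\}$ and $\{k,\beta\}$, then $\bar\alpha$ and $\bar\beta$ play the roles of $h$ and $k$ at $v$. This class is in bijection with $\Omega_\sigma$. The same holds with $\alpha$ and $\beta$ interchanged.
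\item If the passages are $\{h,k\}$ and $\{\alpha,\beta\}$, then the new edges form a detour from $v$ to itself. Such a tour comes from a tour in $\Omega_{\sigma+hk}$ by inserting the detour into one of the $d-1$ other free passages at $v$, in one of two directions. This class has $(2d-2)Z_{\sigma+hk}=\theta Z$ elements.
\end{itemize}
These correspondences preserve the signs on $H$. So there are $(2+\theta)Z$ tours in all, and the means of $a$ on the three classes are $\bar a$, $\bar a$ and $\bar a+\eta$. The overall mean is $\bar a+\theta\eta/(2+\theta)$. The variance of the class mean is $2\theta\eta^2/(2+\theta)^2$.

Next consider the openings of $G'$ at $u$ that extend $\sigma$. If such an opening pairs $\bar\alpha$ with $\bar\beta$ and is connected, one of its lobes vanishes on $H$. It then contributes zero to $Q^u_\sigma(a,a)$. Otherwise $\bar\alpha$ and $\bar\beta$ are paired with some $x,x'\in R\setminus\{h,k\}$. Contracting the new edges gives an opening of $G$ with the block $\{h,k,x,x'\}$. This map is two-to-one, and it preserves connectivity and the restrictions of $\ell_1,\ell_2$ to $H$. Hence $Q^u_\sigma(a,a)=2Q_{hk}$ in $G'$, where $Q_{hk}$ is the part of the sum $Q^v_\sigma(a,a)$ in $G$ over openings whose block of size four contains $h$ and $k$.

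Apply Lemma~\ref{lem:four} to $G'$ at $u$, and multiply by $2+\theta$. Since $\theta\le1$, we get
\begin{equation}\label{eq:pinch}
\frac{8Q_{hk}}Z\le(2+\theta)\bar a^2+2\theta\eta\bar a-\frac{2-\theta}{2+\theta}\,\theta\eta^2
\le(2+\theta)\bar a^2+2\theta\eta\bar a-\frac13\theta\eta^2 .
\end{equation}

\paragraph{Summing over pairs.}
Let $\overline V$ be the left-hand side in Lemma~\ref{lem:influence}. Summing over the $d(2d-1)$ unordered pairs $\{h,k\}\subseteq R$, and using the definition of $\theta_{hk}$, we have
\[
\sum\theta_{hk}=2d(d-1),\qquad\sum\theta_{hk}\eta_{hk}=0,\qquad\sum\theta_{hk}\eta_{hk}^2=2d(d-1)\overline V .
\]
A block of size four contains six pairs, so
\[
\sum\frac{8Q_{hk}}Z=\frac{48\,Q^v_\sigma(a,a)}Z=6d(d-1)\,K^v_\sigma(a,a).
\]
Thus the sum of \eqref{eq:pinch} over all pairs reads
\[
6d(d-1)\,K^v_\sigma(a,a)\le2d(3d-2)\,\bar a^2-\tfrac23d(d-1)\,\overline V .
\]
This gives $\overline V\le\frac{3(3d-2)}{d-1}\bar a^2-9K^v_\sigma(a,a)$. The first coefficient is at most $12$ for $d\ge2$.
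\end{proof}

\subsection{Monotonicity of the potential}\label{sec:monotone}

Whatever flow leaves the tours with $T(h)=k$ arrives at tours with some other answer $T(h)=x$. The next lemma shows that its first-order effects on the potential at the two ends cancel.

\begin{lemma}[exchange symmetry]\label{lem:exchange}
Let $h,k,x$ be distinct half-edges at one vertex, all free in $\sigma$. Let $v$ be a vertex, possibly the same one, with at least four free half-edges in $\sigma+hk$. For every quadratic form $a$,
\[
Q^v_{\sigma+hk}(y_{hx},a)=Q^v_{\sigma+hx}(y_{hk},a).
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $a=p^2$. Interchanging $k$ and $x$ is a bijection $\Pi\mapsto\Pi^*$ from the openings at $v$ that extend $\sigma+hk$ to those that extend $\sigma+hx$. Let $B$ be the block of $\Pi$ that contains $x$, and let $B^*=(B\setminus\{x\})\cup\{k\}$.

The matrices of $\omega_\Pi(\one_{\{h,x\}},p)$ and $\omega_{\Pi^*}(\one_{\{h,k\}},p)$ both contain the rows $\one_{\{h,x\}}$ and $\one_{\{h,k\}}$. Up to the order of their rows, they differ only in that $\one_B$ is replaced by
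\[
\one_{B^*}=\one_B+\one_{\{h,k\}}-\one_{\{h,x\}} .
\]
So the two determinants agree up to sign. Apply Lemma~\ref{lem:det} and sum over $\Pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:monotone}]
After each round $j<i$, the vertex $v$ still has at least four free half-edges. We show that $K^v_{\sigma_j}(a_j,a_j)$, for $0\le j<i$, is a submartingale. This suffices because $a_0=0$.

Fix $1\le j<i$ and condition on $\F_{j-1}$. Write $\sigma=\sigma_{j-1}$ and $a=a_{j-1}$. Fix the queried half-edge $h$ as well, which determines $\phi=\phi_j$. Below, $k,x,x'$ range over the other free half-edges at the vertex of $h$. Let $b^{(k)}$ be the form \eqref{eq:increment} for the answer $k$. We claim that
\begin{equation}\label{eq:step}
\sum_kQ^v_{\sigma+hk}\bigl(a+b^{(k)},a+b^{(k)}\bigr)\ge\sum_kQ^v_{\sigma+hk}(a,a).
\end{equation}

The cross terms on the left are a multiple of
\[
\sum_{k\ne x}\bigl(\phi(k)-\phi(x)\bigr)\,Q^v_{\sigma+hk}(y_{hx},a).
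\]
This sum is zero, because Lemma~\ref{lem:exchange} makes the summand antisymmetric in $k$ and $x$.

The terms quadratic in $b^{(k)}$ are a positive multiple of
\[
\sum_k\sum_{x,x'\ne k}\bigl(\phi(k)-\phi(x)\bigr)\bigl(\phi(k)-\phi(x')\bigr)\,W(k,x,x'),
\qquad W(k,x,x')=Q^v_{\sigma+hk}(y_{hx},y_{hx'}).
\]
By Lemma~\ref{lem:det}, $W$ is nonnegative and vanishes when $x=x'$. It is symmetric in $x,x'$ by definition, and in $k,x$ by Lemma~\ref{lem:exchange}. So it is symmetric in all three arguments. The six orderings of a triple $\{k,x,x'\}$ together contribute
\[
W(k,x,x')\Bigl[(\phi(k)-\phi(x))^2+(\phi(x)-\phi(x'))^2+(\phi(x')-\phi(k))^2\Bigr]\ge0 .
\]
This proves \eqref{eq:step}.

Let $2d$ and $2d'$ be the numbers of free half-edges at $v$ before and after round $j$. The answer $k$ has probability $Z_{\sigma+hk}/Z_\sigma$, and $Q^v_{\sigma+hk}=0$ when this probability is zero. So \eqref{eq:step} gives
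\begin{equation}\label{eq:average}
\E\bigl[K^v_{\sigma_j}(a_j,a_j)\mid\F_{j-1}\bigr]\ge\frac4{\binom{d'}2Z_\sigma}\;\E_h\Bigl[\sum_kQ^v_{\sigma+hk}(a,a)\Bigr],
\end{equation}
where $\E_h$ averages over the queried half-edge. There are two cases.
\begin{itemize}
\item If round $j$ is not at $v$, then $d'=d$. Every opening at $v$ pairs $h$ with exactly one $k$, so the inner sum equals $Q^v_\sigma(a,a)$.
\item If round $j$ is at $v$, then $d'=d-1$. An opening contributes to the inner sum exactly when $h$ lies outside its block of size four. This has probability $(d-2)/d=\binom{d-1}2/\binom d2$.
\end{itemize}
In both cases the right-hand side of \eqref{eq:average} equals $K^v_\sigma(a,a)$.
\end{proof}

\section{Sampling and Counting Euler Tours}\label{sec:counting}

\begin{proof}[Proof of Theorem~\ref{thm:fpras}]
An initial tour can be found in linear time. Store the tour as a sequence of half-edges in a balanced search tree with reversal flags, and keep a list of the passages at each vertex. A step of $\PK$ then takes $O(\log m)$ time. The claim about sampling follows from Theorem~\ref{thm:main}.

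For counting, let $Z(G)$ be the number of tours. If all degrees are two, then $Z(G)=1$. Otherwise choose a vertex $v$ with $d_v\ge2$ and distinct $h,k_1,k_2\in H_v$. For $k\in\{k_1,k_2\}$, let $G_{hk}$ be obtained by moving $h$ and $k$ to a new vertex of degree two. Its tours are the tours of $G$ with $T(h)=k$. By \eqref{eq:theta} with the empty pinning, whenever $\theta_{hk}>0$ we have
\begin{equation}\label{eq:recursion}
Z(G)=\frac{2d_v-2}{\theta_{hk}}\,Z(G_{hk}),\qquad\theta_{hk}=\Pr[o\ne k].
\end{equation}
Here $o$ can be computed from a tour in time $O(m)$.

We have $\theta_{hk_1}+\theta_{hk_2}\ge1$. Draw $O(\log m)$ independent tours, and take the $k\in\{k_1,k_2\}$ for which the event $o\ne k$ is more frequent. Then $\theta_{hk}>0$, so $G_{hk}$ is connected. By Hoeffding's inequality, $\theta_{hk}\ge1/3$ except with probability $1/(100m)$. Recurse on $G_{hk}$. This produces at most $m$ graphs, each with $m$ edges.

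For each of these graphs, estimate $\theta_{hk}$ by a fresh run of the chain started from stationarity. Record $S=\lceil1000m/\eps^2\rceil$ tours, spaced $52m^2$ steps apart, and take the frequency of $o\ne k$. By Theorem~\ref{thm:main}, the nontrivial eigenvalues of the spaced chain lie in $[0,1/\mathrm e]$. The estimate is therefore unbiased, with variance at most $3\theta_{hk}(1-\theta_{hk})/S\le6\theta_{hk}^2/S$.

Given the sequence of graphs, these estimates are independent. Their product has relative variance at most $\mathrm e^{6m/S}-1\le\eps^2/100$. By Chebyshev's inequality, it is within a factor $1\pm\eps/2$ of $\prod\theta_{hk}$ except with probability $1/25$. Substituting into \eqref{eq:recursion} gives $Z(G)$ within a factor $1\pm\eps$.

This procedure uses $O(m\log m)$ stationary tours. Replace each by the output of the sampler, with total variation errors summing to at most $1/100$. The total failure probability is below $1/4$. The running time is $\widetilde O\bigl(m(m^3+Sm^2)\bigr)=\widetilde O(m^4\eps^{-2})$.
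\end{proof}

\section{Related Work and Future Directions}\label{sec:related}

Adding up transport costs along a sequence of pinnings is the idea we take from~\cite{CFJMYZ25}. Flows that are built by conditioning on one element at a time go back to Feder and Mihail~\cite{FM92}. The use of quadratic forms with one positive eigenvalue in sampling and counting comes from the theory of log-concave and Lorentzian polynomials~\cite{ALOV19,BH20}. Unimodular representations of the Euler tours of a $4$-regular graph, which are related to Lemma~\ref{lem:det}, are due to Bouchet~\cite{Bou87} and to Brijder and Traldi~\cite{BT20}.

In September 2026, OpenAI announced an FPRAS for perfect matchings in general graphs~\cite{OAI26}. We recall a companion announcement of an FPRAS for the common bases of two matroids, whose analysis also moves a signed demand down a tree of conditionings under the control of a Lorentzian form. We have not checked that work and do not rely on it, but we claim no priority for that general idea. Through the encoding of tours by orientations and arborescences in~\cite{BW05}, an FPRAS for common bases would give another proof that Euler tours have an FPRAS. It would not by itself bound the mixing time of the Kotzig chain, which is our main result.

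We do not claim that the bounds of Theorem~\ref{thm:main} are tight. We know of no graph on which the Kotzig chain needs more than $\widetilde O(m)$ steps. Our proof loses one factor of $m$ because it charges the whole variance to every round, and another in passing from the spectral gap to the mixing time. A log-Sobolev version of Theorem~\ref{thm:general} would address the second loss.

Finally, Theorem~\ref{thm:general} asks only for a gap for one revealed coordinate and a bound on accumulated errors. It would be interesting to find other chains without a usable encoding of canonical paths for which a monotone potential supplies this bound.

\end{document}
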